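\documentclass[12pt,letterpaper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\subseteq}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\up}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}

\title{Coarse Thresholds Come from Bounded Hypergraphs}
\author{Claude}
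\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The event that a random set contains an edge of a hypergraph has a coarse threshold whenever the edges have bounded size. In 1999 Friedgut conjectured the converse: every increasing event with a coarse threshold is close to one generated by sets of bounded size. We prove this conjecture. If the probability $\mu$ of the event satisfies $p\,d\mu/dp\le K\mu$, then sets of size $\exp(O(K/\ep)^3)$ give an approximation with error $\ep\mu$. This holds for every $p$, however small $\mu$ is, and an exponential dependence on $K$ is necessary.
\end{abstract}

\section{Introduction}
Let $\cH$ be a hypergraph on a finite set $V$, possibly with repeated edges. We write $\up{\cH}$ for the family of subsets of $V$ containing an edge of $\cH$; every increasing family has this form. We call $\cH$ \textit{$r$-bounded} if no edge has more than $r$ vertices. A non-empty $\cH$ is \textit{$q$-spread} if each set $A$ lies in at most $q^{|A|}|\cH|$ edges. A \textit{$p$-random set} includes each vertex of $V$ independently with probability $p$, and $\mu_p$ denotes its distribution.

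The size of the edges enters both of the basic questions about thresholds, namely where they are and how wide they are. For the first question, Frankston, Kahn, Narayanan, and Park~\cite{FKNP} built on the work of Alweiss, Lovett, Wu, and Zhang~\cite{ALWZ} to obtain the following.

\begin{thm}[\cite{FKNP}]\label{thm:FKNP}
There is an absolute constant $C$ such that if $\cH$ is $r$-bounded and $q$-spread, where $r\ge 2$, then $\mu_p(\up{\cH})>1/2$ for all $p\ge Cq\log r$.
\end{thm}

Kahn, Narayanan, and Park~\cite{KNP} removed the factor $\log r$ for squares of Hamiltonian cycles. Spiro~\cite{Spiro} then showed that, under a spread condition imposed separately at several scales, $\log r$ can be replaced by the number of scales.

Here we ask when $r$ itself can be replaced by a constant, at the price of changing $\up{\cH}$ on an event of small probability. This turns out to be the question of width. An $r$-bounded hypergraph satisfies $p\frac{d}{dp}\mu_p(\up{\cH})\le r$, so its threshold is coarse when $r$ is bounded. Friedgut proposed that all coarse thresholds arise in this way.

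\begin{conj}[{\cite[Conjecture 1.5]{Friedgut}}]\label{conj:F}
For all $K,\ep>0$ there is an $r$ with the following property. If $p\frac{d}{dp}\mu_p(\up{\cH})\le K$, then some $r$-bounded hypergraph $\cG$ satisfies $\mu_p(\up{\cH}\triangle\up{\cG})\le\ep$.
\end{conj}

In the language of Boolean functions, this says that a monotone function of bounded total influence is close to a monotone DNF of bounded width; see \cite[Section 10.5]{OD}.

When $p$ is bounded away from $0$ and $1$, the conjecture follows from Friedgut's junta theorem~\cite{Junta}. For small $p$, Friedgut~\cite{Friedgut} proved it for graph properties by exploiting their symmetry. Without symmetry, Bourgain~\cite{Bourgain} showed that the probability of $\up{\cH}$ can be noticeably increased by conditioning on a bounded set, and Keevash, Lifshitz, Long, and Minzer~\cite{KLLM} sharpened his bounds. Dinur, Filmus, and Harsha~\cite{DFH} obtained approximations of bounded width for monotone functions whose distance from a polynomial of degree $d$ is small in terms of $d$. The closest result we know of is due to Hatami~\cite{Hatami}, who proved that membership of a set $x$ in $\up{\cH}$ is nearly determined by a certain subset $J(x)\sub x$ of bounded expected size. His approximating function need not be increasing, so it does not supply the hypergraph $\cG$.

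We prove Conjecture~\ref{conj:F} in a form which remains meaningful for unlikely events. It is stated in terms of the following parameter.

\begin{defn}
The \textit{slope} of a non-empty hypergraph $\cH$ at $p\in(0,1)$ is
\[s_p(\cH):=\frac{d\log\mu_p(\up{\cH})}{d\log p}.\]
\end{defn}

Call a vertex $v$ of a set $x\in\up{\cH}$ \textit{pivotal} if $x\sm\{v\}\notin\up{\cH}$. By the Margulis--Russo formula, $s_p(\cH)$ is the expected number of pivotal vertices of a $p$-random set conditioned to lie in $\up{\cH}$. Two easy observations indicate what one can hope to prove. The second concerns the dual of the tribes function, for which a bound of this type is due to O'Donnell and Wimmer~\cite{OW}.

\begin{prop}\label{prop:easy}
Slope and edge size are related as follows.
\begin{itemize}
\item[(a)] If $\cH$ is non-empty and $r$-bounded, then $s_p(\cH)\le r$ for all $p$.
\item[(b)] For each integer $t\ge1$ there is a hypergraph $\cH$ with $s_{1/2}(\cH)\le t+1$ such that every $r$-bounded $\cG$ with $\mu_{1/2}(\up{\cH}\triangle\up{\cG})\le\ep\mu_{1/2}(\up{\cH})$ has $r\ge(1-\ep)2^t$.
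\end{itemize}
\end{prop}
\begin{proof}
A pivotal vertex of $x$ belongs to every edge contained in $x$, which gives (a).

For (b), take $m=2^t$ disjoint blocks of size $t$, and let the edges of $\cH$ be the sets with one vertex in each block. Let $X$ be a $1/2$-random set conditioned to meet every block. A given block contains exactly one vertex of $X$ with probability $t/(m-1)$, so the slope is $mt/(m-1)\le t+1$.

Obtain $X'$ from $X$ by emptying a uniformly random block. Then $X'$ is a $1/2$-random set conditioned to miss exactly one block. This event is disjoint from $\up{\cH}$ and has probability $(1-1/m)^{m-1}\ge\mu_{1/2}(\up{\cH})$. Hence $\Pr[X\notin\up{\cG}]+\Pr[X'\in\up{\cG}]\le\ep$. An edge of $\cG$ meets at most $r$ blocks, so $\Pr[X\in\up{\cG},\ X'\notin\up{\cG}]\le r/m$. Adding these bounds gives $1\le\ep+r/m$.
\end{proof}

Our main result is an approximate converse to Proposition~\ref{prop:easy}(a).

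\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $p,\ep\in(0,1)$ and $K\ge1$, and let $\cH$ be a non-empty hypergraph on $V$ with $s_p(\cH)\le K$. Then there is an $r$-bounded hypergraph $\cG$ on $V$ such that
\[r\le\exp\big(C(K/\ep)^3\big)\qquad\text{and}\qquad\mu_p(\up{\cH}\triangle\up{\cG})\le\ep\,\mu_p(\up{\cH}).\]
If $p\le1/2$, then $\cG$ can be chosen invariant under every permutation of $V$ preserving $\up{\cH}$.
\end{thm}

By Proposition~\ref{prop:easy}(b), the dependence on $K$ is best possible apart from the exponent $3$. The last sentence of the theorem recovers Friedgut's approximation theorem for graph properties, and extends it to any group of symmetries. With additive error we get Conjecture~\ref{conj:F}, together with a statement that needs no hypothesis on $\cH$.

\begin{cor}\label{cor:F}
Let $K\ge1$, $\ep\in(0,1)$, and $r=\exp(C(K/\ep)^3)$. Then Conjecture~\ref{conj:F} holds with this $r$. Consequently, for every hypergraph $\cH$ there is a set $P\sub(0,1)$ with $\int_P dp/p\le1/K$ such that for each $p\in(0,1)\sm P$, some $r$-bounded $\cG$ satisfies $\mu_p(\up{\cH}\triangle\up{\cG})\le\ep$.
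\end{cor}

\section{Proof of Theorem~\ref{thm:main}}
Our only substantial outside input is an estimate of Bourgain~\cite{Bourgain}, stated below as Theorem~\ref{thm:Bourgain}. The idea of describing $x$ by the members of a sparse hypergraph that it contains, with this hypergraph enlarged one size at a time, is taken from Hatami~\cite{Hatami}. We first prove the main lemma, which produces an \emph{increasing} function of this data. We then prove three lemmas which supply its hypotheses, and finally we combine them.

Throughout, $X$ and $Y$ are independent $p$-random subsets of $V$, and we identify sets with their indicator vectors. For $u:2^V\to\R$ we write $\|u\|_2^2=\E[u(X)^2]$ and
\[D_vu(x)=u(x+v)-u(x-v),\]
where $x+v=x\cup\{v\}$ and $x-v=x\sm\{v\}$.

\subsection{The Main Lemma}
Given a hypergraph $\cS$ without repeated edges, let
\[J(x)=\bigcup\{S\in\cS:S\sub x\}.\]
Note that $J$ is increasing, that $J(J(x))=J(x)$, and that $J(x-v)=J(x)$ whenever $v\notin J(x)$.

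Suppose we want to approximate an increasing function $g$ by an increasing function of $J(x)$. The natural candidate is the conditional expectation of $g$ given $J(x)$. This can fail to be increasing, because the conditioning also records which edges of $\cS$ are absent, and the larger $J(x)$ is, the more this restricts the rest of $x$.

We instead let each vertex play one of two roles. We build a set $z$ by taking $J(z)$ from $x$ and all other vertices from a second set $y$, and we maximize $g(z)$. The maximum is increasing in $x$, depends on $x$ only through $J(x)$, and equals $g(x)$ when $y=x$. We then change $y$ from $x$ to an independent random set, one vertex at a time. A step has an effect only if the vertex is useful in both roles, and a spread condition on $\cS$ makes this rare.

To state the conditions, define a \textit{weighting} to be a function $w:2^V\to[0,\infty)$, and call it \textit{$k$-bounded} if $w(A)=0$ for $|A|>k$. Its \textit{mass} and its \textit{degrees} are
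\[\|w\|=\sum_Aw(A)p^{|A|},\qquad d_w(B)=\sum_{A\supseteq B}w(A)p^{|A\sm B|}.\]
We regard $\cS$ as the weighting $\one_{\cS}$, so that $\|\cS\|$ is the expected number of its edges inside $X$. If $A$ is sampled with probability proportional to $w(A)p^{|A|}$, then $\Pr[B\sub A]=p^{|B|}d_w(B)/\|w\|$. Thus an upper bound on $d_w(B)$ is a spread condition at the set $B$.

\begin{defn}
A weighting $w$ \textit{controls} a function $u:2^V\to\R$ if for all $x$ and $v$,
\[D_vu(x)\le\sum_{A:\ v\in A\sub x+v}w(A).\]
A hypergraph $\cS$ is a \textit{$\delta$-core} for $w$ if $d_w(B)+d_{\one_{\cS}}(B)\le\delta$ for every non-empty set $B\notin\cS$.
\end{defn}

\begin{lem}\label{lem:main}
Let $g:2^V\to[0,1]$ be increasing and controlled by a $k$-bounded weighting $w$, and let $\cS$ be a $k$-bounded $\delta$-core for $w$. Define
\[M(x,y)=\max\{g(z):J(z)\sub x,\ z\sm J(z)\sub y\},\qquad h(x)=\E[M(x,Y)].\]
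Then $h$ is increasing, $h(x)=h(J(x))$ for all $x$, and
\[\|g-h\|_2^2\le4k\,8^k\,\delta\|w\|.\]
\end{lem}
\begin{proof}
Say that $z$ is \textit{allowed} for $(x,y)$ if it satisfies the two conditions in the maximum. The empty set is always allowed, so $M$ is well defined, and it is increasing in both arguments. Since $J(z)$ is a union of edges of $\cS$, we have $J(z)\sub x$ if and only if $J(z)\sub J(x)$. Hence $M(x,y)=M(J(x),y)$, and the first two assertions follow. Every set allowed for $(x,x)$ is a subset of $x$, and $x$ itself is allowed, so
\begin{equation}\label{eq:diag}M(x,x)=g(x).\end{equation}

For a vertex $v$ and a set $z$, define
\[\ell_v(z)=\sum_{A\sub z+v:\ v\in A\sm J(A)}w(A).\]
This function is increasing in $z$ and does not depend on whether $v\in z$. For functions of a pair $(x,y)$, we write $D^x_v$ and $D^y_v$ for $D_v$ applied to the first and second argument.

\begin{claim}\label{cl:lip}
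For all $x,y,v$ we have $0\le D_v^yM(x,y)\le\ell_v(x\cup y)$.
\end{claim}
\begin{proof}
Let $z$ attain $M(x,y+v)$. If $v\notin z\sm J(z)$, then $z$ is allowed for $(x,y-v)$, and the difference is zero. Otherwise $J(z-v)=J(z)$, so $z-v$ is allowed for $(x,y-v)$. Therefore
\[D_v^yM(x,y)\le g(z)-g(z-v)\le\sum_{A:\ v\in A\sub z}w(A).\]
Each $A$ in this sum lies in $(x\cup y)+v$, and has $v\notin J(A)$ because $J(A)\sub J(z)$.
\end{proof}

Let $Z=X\cup Y$, and let $j_v(Z)$ be the indicator of the event $v\in J(Z+v)$.

\begin{claim}\label{cl:swap}
We have $\displaystyle\|g-h\|_2^2\le\sum_vp\,\E\big[\ell_v(Z)^2+4\ell_v(Z)j_v(Z)\big]$.
\end{claim}
\begin{proof}
Put $\Psi(x,y)=(M(x,y)-h(x))^2$, so that $\|g-h\|_2^2=\E[\Psi(X,X)]$ by \eqref{eq:diag}. For fixed $x$, the quantity $\E[\Psi(x,Y)]$ is the variance of $M(x,Y)$. The Efron--Stein inequality and Claim~\ref{cl:lip} thus give
\begin{equation}\label{eq:ES}\E[\Psi(X,Y)]\le\sum_vp(1-p)\,\E[(D_v^yM(X,Y))^2]\le\sum_vp\,\E[\ell_v(Z)^2].\end{equation}

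We compare the two expectations by Lindeberg's replacement method. If $a,b$ are independent Bernoulli variables of mean $p$ and $\phi:\{0,1\}^2\to\R$, then
\[\E[\phi(a,a)]-\E[\phi(a,b)]=p(1-p)\big(\phi(1,1)-\phi(1,0)-\phi(0,1)+\phi(0,0)\big).\]
Label $V=\{1,\ldots,n\}$, and let $Y_v$ agree with $X$ on $\{1,\ldots,v\}$ and with $Y$ elsewhere. Thus $Y_0=Y$ and $Y_n=X$. Conditioning on $X-v$ and $Y-v$ and using the identity above, we get
\begin{equation}\label{eq:step}\E[\Psi(X,Y_v)]-\E[\Psi(X,Y_{v-1})]=p(1-p)\,\E[D_v^xD_v^y\Psi(X,Y_v)].\end{equation}

If $j_v(Z)=0$, then $v\notin J(X+v)$, so $J(X+v)=J(X-v)$. As $\Psi$ depends on its first argument only through $J$, the mixed difference in \eqref{eq:step} vanishes in this case. In general $|M-h|\le1$, so $|D_v^y\Psi|\le2D^y_vM$. Since $X\cup Y_v\sub Z$, Claim~\ref{cl:lip} shows that the mixed difference is at most $4\ell_v(Z)$ in absolute value. Hence \eqref{eq:step} is at most $4p\,\E[\ell_v(Z)j_v(Z)]$. Summing over $v$ and adding \eqref{eq:ES} proves the claim.
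\end{proof}

It remains to bound the sum in Claim~\ref{cl:swap}. Writing $w^+=w+\one_{\cS}$, we have
\[\ell_v(Z)+j_v(Z)\le\sum_{A':\ v\in A'\sub Z+v}w^+(A').\]
If $A$ and $A'$ both contain $v$ and have size at most $k$, then
\[p\Pr[A\cup A'\sub Z+v]\le p(2p)^{|A\cup A'|-1}\le4^kp^{|A\cup A'|}.\]
It follows that
\begin{equation}\label{eq:pairs}\|g-h\|_2^2\le4\cdot4^k\sum_Aw(A)p^{|A|}\sum_{v\in A\sm J(A)}\ \sum_{A'\ni v}w^+(A')p^{|A'\sm A|}.\end{equation}
Fix $A$ and $v$, and group the innermost sum according to $B=A\cap A'$. The set $B$ is a subset of $A$ containing $v$, and $v\notin J(A)$, so $B\notin\cS$. Its group therefore contributes at most $d_{w^+}(B)\le\delta$. There are at most $2^k$ choices for $B$ and at most $k$ for $v$, so \eqref{eq:pairs} is at most $4k\,8^k\delta\|w\|$.
\end{proof}

\subsection{Auxiliary Lemmas}
We begin by showing that every weighting has a core of comparable mass.

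\begin{lem}\label{lem:core}
Let $k\ge1$ be an integer and $\delta>0$. Every $k$-bounded weighting $w$ has a $k$-bounded $\delta$-core $\cS$ with $\|\cS\|\le(1+2^k/\delta)^k\|w\|$. Moreover, $\cS$ is invariant under every permutation preserving $w$.
\end{lem}
\begin{proof}
For $j=k,k-1,\ldots,1$ in turn, put a set $B$ of size $j$ in $\cS$ exactly when
\[d_w(B)+\sum_{S\in\cS:\ S\supsetneq B}p^{|S\sm B|}>\delta.\]
The result is an invariant $\delta$-core. Let $\Lambda_j=\|w\|+\sum_{S\in\cS,\,|S|\ge j}p^{|S|}$. Multiply the displayed inequality by $p^{|B|}$ and sum over the sets $B\in\cS$ of size $j$. A set of size at most $k$ has at most $2^k$ subsets, so this gives $\delta(\Lambda_j-\Lambda_{j+1})\le2^k\Lambda_{j+1}$. As $\Lambda_{k+1}=\|w\|$, the bound follows.
\end{proof}

The indicator of $\up{\cH}$ need not be controlled by a bounded weighting of small mass, so we first approximate it by a polynomial which is. Every $F:2^V\to\R$ has a unique expansion
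\[F=\sum_{S\sub V}a_S(F)\chi_S,\qquad\chi_S(x)=\prod_{v\in S}(x_v-p).\]
The functions $\chi_S$ are orthogonal, with $|\chi_S|\le1$ and $\|\chi_S\|_2^2=(p(1-p))^{|S|}$. The \textit{total influence} of $F$ is $\sum_vp(1-p)\|D_vF\|_2^2$. We use Bourgain's estimate in the form given in \cite[Theorem 10.47]{OD}.

\begin{thm}[\cite{Bourgain,OD}]\label{thm:Bourgain}
There is an absolute constant $C_0$ with the following property. Let $F:2^V\to\{-1,1\}$ have total influence at most $I$, where $I\ge1$. Let $0<\eta<1/2$ and $k\ge I/\eta$. Then to each $x\sub V$ one can assign a family $\cF_x$ of at most $e^{C_0k^2}$ sets, each of size at most $k$, so that
\[\E\Big[\sum_{S\notin\cF_X}a_S(F)^2\chi_S(X)^2\Big]\le2\eta.\]
\end{thm}

To get an error proportional to $\mu_p(\up{\cH})$, we apply this to a disjoint union of copies of $\cH$.

\begin{lem}\label{lem:poly}
There is an absolute constant $C_1$ with the following property. Let $p\le1/2$, $K\ge1$, and $s_p(\cH)\le K$. Let $f$ be the indicator of $\up{\cH}$, and write $\mu=\mu_p(\up{\cH})$ and $a_S=a_S(f)$. If $0<\eta<1/2$ and $k=\lceil4K/\eta\rceil$, then there is a $\tau>0$ such that $\cA=\{S:1\le|S|\le k,\ |a_S|\ge\tau\}$ satisfies
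\[\Big\|f-\mu-\sum_{S\in\cA}a_S\chi_S\Big\|_2^2\le6\eta\mu\qquad\text{and}\qquad\sum_{S\in\cA}|a_S|p^{|S|}\le e^{C_1k^2}\mu.\]
\end{lem}
\begin{proof}
Let $m=\lceil1/(2\mu)\rceil$, so that $1/2\le m\mu\le1$ and $(m-1)\mu<1/2$. On $m$ disjoint copies of $V$, define
\[F(x^1,\ldots,x^m)=1-2\prod_{i=1}^m(1-f(x^i)).\]
By the Margulis--Russo formula, $\sum_vp\,\E[D_vf(X)]=s_p(\cH)\mu$. Thus $F$ has total influence at most $4mK\mu\le4K$, and Theorem~\ref{thm:Bourgain} applies with $I=4K$.

If $S$ is a non-empty subset of one copy of $V$, then $a_S(F)=\lambda a_S$, where $\lambda=2(1-\mu)^{m-1}$ (and $\lambda=2$ if $m=1$). Note that $1\le\lambda\le2$. Choose $\tau$ so that $4\tau^2e^{C_0k^2}=\eta$, and consider all copies of the non-empty sets $S\notin\cA$. For any $x$, those which lie in $\cF_x$ have size at most $k$, and hence have $|a_S(F)|\le2\tau$. Splitting the sum according to membership in $\cF_x$, we obtain
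\[m\sum_{S\notin\cA,\ S\ne\emptyset}a_S^2\|\chi_S\|_2^2\le2\eta+4\tau^2e^{C_0k^2}=3\eta.\]
Since $1/m\le2\mu$, this is the first bound. For the second, $p\le1/2$ and Parseval's identity give
\[\sum_{S\in\cA}|a_S|p^{|S|}\le\frac{2^k}{\tau}\sum_Sa_S^2\|\chi_S\|_2^2=\frac{2^k}{\tau}\mu,\]
and $2^k/\tau\le e^{C_1k^2}$ for a suitable $C_1$ because $1/\eta\le k$.
\end{proof}

This polynomial is generally not increasing. We repair it one coordinate at a time, as is done by sorting in monotonicity testing~\cite{GGLRS}, except that we average each violating pair, as in isotonic regression. The point of the next lemma is that averaging nearly preserves control.

It is convenient to identify a weighting $w$ with the multilinear polynomial $Q(x)=\sum_Aw(A)\prod_{v\in A}x_v$. Then $w$ controls $u$ exactly when $D_vu\le\partial_vQ$ on $\{0,1\}^V$ for all $v$, and $\|w\|=Q(p\one)$, where $\one$ is the all-ones vector.

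\begin{lem}\label{lem:monotone}
Let $f:2^V\to[0,1]$ be increasing, and let $u:2^V\to\R$ be controlled by a weighting $Q(x)$. Then there is an increasing $g:2^V\to[0,1]$ which is controlled by $Q(x+p\one)$ and satisfies $\|f-g\|_2\le\|f-u\|_2$.
\end{lem}
\begin{proof}
Fix a vertex $v$. Write $u_0(x)=u(x-v)$, $u_1(x)=u(x+v)$, and $\bar u=(1-p)u_0+pu_1$, and define
\[P_vu(x)=\begin{cases}\min\{u_0(x),\bar u(x)\}&\text{if }v\notin x,\\ \max\{u_1(x),\bar u(x)\}&\text{if }v\in x.\end{cases}\]
Thus $P_v$ does nothing where $u_0\le u_1$, and replaces both values by $\bar u$ where $u_0>u_1$. In particular,
\begin{equation}\label{eq:own}D_vP_vu=\max\{D_vu,0\}.\end{equation}
Conditional on $X-v$, the mean of $(f-u)^2$ is $(\bar f-\bar u)^2+p(1-p)(D_vf-D_vu)^2$. Applying $P_v$ does not change $\bar u$, and $D_vf\ge0$, so \eqref{eq:own} implies $\|f-P_vu\|_2\le\|f-u\|_2$.

Now let $v'\ne v$. For real numbers, both $\min\{a,b\}-\min\{c,d\}$ and $\max\{a,b\}-\max\{c,d\}$ lie between $a-c$ and $b-d$. Therefore
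\begin{equation}\label{eq:other}D_{v'}P_vu(x)\text{ lies between }D_{v'}u(x)\text{ and }D_{v'}\bar u(x).\end{equation}
It follows that if $D_{v'}u\ge0$ everywhere, then the same is true of $P_vu$.

We next check that $Q(x+pe_v)$ controls $P_vu$, where $e_v$ is the unit vector at $v$. The polynomial $\partial_{v'}Q$ is multilinear with non-negative coefficients. Hence $D_{v'}u(x)\le\partial_{v'}Q(x+pe_v)$, and also
\[D_{v'}\bar u(x)\le(1-p)\,\partial_{v'}Q(x-v)+p\,\partial_{v'}Q(x+v)=\partial_{v'}Q\big((x-v)+pe_v\big)\le\partial_{v'}Q(x+pe_v).\]
By \eqref{eq:other} this settles every direction $v'\ne v$. The direction $v$ follows from \eqref{eq:own}, since $\partial_vQ$ is non-negative and does not involve $x_v$.

Applying $P_v$ once for each $v\in V$, in any order, therefore gives an increasing function which is controlled by $Q(x+p\one)$ and is no further from $f$ than $u$ is. Truncating its values to $[0,1]$ preserves all three properties.
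\end{proof}

\subsection{Completing the Proof}
The lemmas combine to give the following structural statement. It has Theorem~\ref{thm:main} as a quick consequence, and it shows in addition that when $p\le1/2$ the edges of $\cG$ can be assembled from rare sets of size $O(K/\ep)$.

\begin{thm}\label{thm:tech}
There is an absolute constant $C_2$ with the following property. Let $p\le1/2$, $K\ge1$, and $0<\eta<1/2$, and put $k=\lceil4K/\eta\rceil$. Let $s_p(\cH)\le K$ and $\mu=\mu_p(\up{\cH})$. Then there are a $k$-bounded hypergraph $\cS$ and an increasing family $\cU$ such that $x\in\cU$ if and only if $J(x)\in\cU$, and
\[\|\cS\|\le e^{C_2k^3}\mu,\qquad\mu_p(\up{\cH}\triangle\,\cU)\le56\eta\mu.\]
Both $\cS$ and $\cU$ are invariant under the group $\Gamma$ of permutations preserving $\up{\cH}$.
\end{thm}
\begin{proof}
Take $f$, $a_S$, and $\cA$ from Lemma~\ref{lem:poly}, and let $u=\mu+\sum_{S\in\cA}a_S\chi_S$. Since $|x_v-p|\le x_v+p$, the function $u$ is controlled by $\sum_{S\in\cA}|a_S|\prod_{v\in S}(x_v+p)$. Let $w$ be the weighting corresponding to
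\[\sum_{S\in\cA}|a_S|\prod_{v\in S}(x_v+2p).\]
It is $k$-bounded and $\Gamma$-invariant, and $\|w\|\le L\mu$ with $L=3^ke^{C_1k^2}$. Lemma~\ref{lem:monotone} gives an increasing $g:2^V\to[0,1]$ which is controlled by $w$ and has $\|f-g\|_2^2\le6\eta\mu$. The functions with these properties form a convex $\Gamma$-invariant set, so by averaging over $\Gamma$ we may assume that $g$ is invariant.

Set $\delta=\eta/(4k\,8^kL)$, and let $\cS$ be the $\delta$-core for $w$ from Lemma~\ref{lem:core}. As $1/\delta=e^{O(k^2)}$, we have $\|\cS\|\le e^{C_2k^3}\mu$. The function $h$ of Lemma~\ref{lem:main} is increasing and $\Gamma$-invariant, satisfies $h(x)=h(J(x))$, and has $\|g-h\|_2^2\le\eta\mu$. Let $\cU=\{x:h(x)\ge1/2\}$. On $\up{\cH}\triangle\,\cU$ we have $|f-h|\ge1/2$, so
\[\mu_p(\up{\cH}\triangle\,\cU)\le4\|f-h\|_2^2\le8\|f-g\|_2^2+8\|g-h\|_2^2\le56\eta\mu.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
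Suppose first that $p\le1/2$. Apply Theorem~\ref{thm:tech} with $\eta=\ep/57$, and let $r=ke^{C_2k^3}/\eta$, which is at most $\exp(C(K/\ep)^3)$ for a suitable $C$. Define
\[\cG=\{T\in\cU:J(T)=T,\ |T|\le r\}.\]
This hypergraph is invariant and $\up{\cG}\sub\cU$. If $x\in\cU$ and $|J(x)|\le r$, then $J(x)$ is an edge of $\cG$. By Markov's inequality,
\[\mu_p(\cU\sm\up{\cG})\le\Pr[|J(X)|>r]\le k\|\cS\|/r\le\eta\mu.\]
The total error is thus at most $57\eta\mu=\ep\mu$.

Now suppose that $p>1/2$. Choose $m$ so that $p'=1-(1-p)^{1/m}\le1/2$. Let $V'=V\times\{1,\ldots,m\}$, let $\pi:V'\to V$ be the projection, and let $\cH'=\{x'\sub V':\pi(x')\in\up{\cH}\}$. The projection of a $p'$-random set is $p$-random, and the pivotal vertices of any $x'$ project to distinct pivotal vertices of $\pi(x')$. Hence $s_{p'}(\cH')\le K$, and the first case gives a hypergraph $\cG'$ approximating $\cH'$.

Independently for each $v$, let $R_v$ be a $p'$-random subset of $\pi^{-1}(v)$ conditioned to be non-empty. Then $X'=\bigcup_{v\in X}R_v$ is a $p'$-random subset of $V'$. We may therefore fix the sets $R_v$ so that the events $X\in\up{\cH}$ and $X'\in\up{\cG'}$ differ with probability at most $\ep\mu_p(\up{\cH})$. The latter event is exactly $X\in\up{\cG}$ for the $r$-bounded hypergraph $\cG=\{\pi(T):T\in\cG',\ T\sub\bigcup_vR_v\}$.
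\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:F}]
Write $\mu=\mu_p(\up{\cH})$ and suppose that $p\,d\mu/dp\le K$. If $\mu\le\ep$, take $\cG$ to have no edges. Otherwise apply Theorem~\ref{thm:main} with $K/\mu$ and $\ep/\mu$ in place of $K$ and $\ep$, which leaves their ratio unchanged. For the second statement, let $P=\{p:p\,d\mu/dp>K\}$. Then $K\int_Pdp/p\le\int_0^1(d\mu/dp)\,dp\le1$.
\end{proof}

\section{Concluding Remarks}
Theorem~\ref{thm:main} allows the slope to take over the role of $\log r$ in Theorem~\ref{thm:FKNP}, once an unlikely part of the event has been discarded.

\begin{cor}
There is an absolute constant $C'$ with the following property. Let $K\ge1$ and $0<\ep\le1/2$, and suppose that $s_p(\cH)\le K$ and $\mu_p(\up{\cH})\le1/3$. Then there is an increasing $\cF\sub\up{\cH}$ with $\mu_p(\cF)\ge(1-\ep)\mu_p(\up{\cH})$ such that every $q$-spread hypergraph whose edges lie in $\cF$ has $p\le C'(K/\ep)^3q$.
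\end{cor}
\begin{proof}
Take $\cG$ from Theorem~\ref{thm:main} and let $\cF=\up{\cH}\cap\up{\cG}$. Given a $q$-spread hypergraph with edges in $\cF$, shrink each edge to an edge of $\cG$, keeping repetitions. The resulting hypergraph is $q$-spread and $r$-bounded. Since $\mu_p(\up{\cG})\le(1+\ep)/3\le1/2$, Theorem~\ref{thm:FKNP} gives the result.
\end{proof}

We do not know the optimal bound in Theorem~\ref{thm:main}. One factor of $K/\ep$ in the exponent is spent on the $k$ rounds of Lemma~\ref{lem:core}, and the other two come from the size of $\cF_x$ in Theorem~\ref{thm:Bourgain}. For $p=1/2$ and additive error, the junta theorem~\cite{Junta} gives $r\le\exp(O(K/\ep))$. It would be interesting to decide whether this bound holds for all $p$.

\begin{thebibliography}{99}

\bibitem{ALWZ}
R.~Alweiss, S.~Lovett, K.~Wu, and J.~Zhang.
Improved bounds for the sunflower lemma.
\textit{Ann. of Math.}, 194(3):795--815, 2021.

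\bibitem{Bourgain}
J.~Bourgain.
On sharp thresholds of monotone properties.
Appendix to \cite{Friedgut}.

\bibitem{DFH}
I.~Dinur, Y.~Filmus, and P.~Harsha.
Sparse juntas on the biased hypercube.
\textit{TheoretiCS}, 3, 2024.

\bibitem{FKNP}
K.~Frankston, J.~Kahn, B.~Narayanan, and J.~Park.
Thresholds versus fractional expectation-thresholds.
\textit{Ann. of Math.}, 194(2):475--495, 2021.

\bibitem{Junta}
E.~Friedgut.
Boolean functions with low average sensitivity depend on few coordinates.
\textit{Combinatorica}, 18(1):27--35, 1998.

\bibitem{Friedgut}
E.~Friedgut.
Sharp thresholds of graph properties, and the $k$-SAT problem.
\textit{J. Amer. Math. Soc.}, 12(4):1017--1054, 1999.

\bibitem{GGLRS}
O.~Goldreich, S.~Goldwasser, E.~Lehman, D.~Ron, and A.~Samorodnitsky.
Testing monotonicity.
\textit{Combinatorica}, 20(3):301--337, 2000.

\bibitem{Hatami}
H.~Hatami.
A structure theorem for Boolean functions with small total influences.
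\textit{Ann. of Math.}, 176(1):509--533, 2012.

\bibitem{KNP}
J.~Kahn, B.~Narayanan, and J.~Park.
The threshold for the square of a Hamilton cycle.
\textit{Proc. Amer. Math. Soc.}, 149(8):3201--3208, 2021.

\bibitem{KLLM}
P.~Keevash, N.~Lifshitz, E.~Long, and D.~Minzer.
Hypercontractivity for global functions and sharp thresholds.
\textit{J. Amer. Math. Soc.}, 37(1):245--279, 2024.

\bibitem{OD}
R.~O'Donnell.
\textit{Analysis of Boolean Functions}.
Cambridge University Press, 2014.

\bibitem{OW}
R.~O'Donnell and K.~Wimmer.
Approximation by DNF: examples and counterexamples.
In \textit{Automata, Languages and Programming (ICALP 2007)}, pages 195--206. Springer, 2007.

\bibitem{Spiro}
S.~Spiro.
A smoother notion of spread hypergraphs.
\textit{Combin. Probab. Comput.}, 32(5):809--818, 2023.

\end{thebibliography}

\end{document}
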